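\documentclass[12pt]{amsart}

\usepackage{times}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand\<{\langle}
\renewcommand\>{\rangle}
\newcommand\CC{\mathbb{C}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\kk{\Bbbk}
\newcommand\fa{\mathfrak{a}}
\newcommand\jj{\mathfrak{j}}
\newcommand\mm{\mathfrak{m}}
\newcommand\nn{\mathfrak{n}}
\newcommand\pp{\mathfrak{p}}
\newcommand\qq{\mathfrak{q}}
\newcommand\rr{\mathfrak{r}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cG{\mathcal{G}}
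\newcommand\cM{\mathcal{M}}
\newcommand\cS{\mathcal{S}}
\newcommand\ttt{\mathbf{t}}
\newcommand\xx{\mathbf{x}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\rank{rank}
\DeclareMathOperator\height{ht}
\DeclareMathOperator\coker{coker}
\DeclareMathOperator\reg{reg}

\begin{document}

\title{Effective binomial primary decomposition over any field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 13F65, 13P10; Secondary: 13D02, 20M25}

\begin{abstract}
The associated primes and primary components of a binomial ideal over
an arbitrary field are described by lattice points, with an exact
criterion for which monomials an embedded component can contain.  If an
associated prime contains $q$ variables, and the ideal is generated in
degree at most $d$ in them, then the component can be chosen to contain
all monomials of degree $(4d)^{F_{q+3}}$ in these variables, where $F_j$
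is the $j$th Fibonacci number.  For large~$d$, degree
$(d/4)^{3^{\lfloor q/3\rfloor-1}}$ can be necessary.  The upper bound
comes from a result on arbitrary homogeneous ideals in $n$ variables,
which also lowers the classical regularity bound $d^{2^{n-2}}$ to
$(4d)^{F_{n-1}}$.
\end{abstract}
\maketitle

\section{Introduction}

Over an algebraically closed field, an ideal generated by binomials is
an intersection of primary binomial ideals \cite{ES}.  In characteristic
zero, Dickenstein, Matusevich, and Miller expressed these components
through lattice points \cite[Theorem~3.2]{DMM}.  Their theorem takes as
input an associated prime~$P$ and, if $P$ is embedded, a monomial
ideal~$K$ lying in a sufficiently high power of the ideal $\mm_J$
generated by the variables in~$P$.  Three questions remain: what happens
over other fields, which primes and which ideals $K$ are allowed, and how
high the power has to be.

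The first two questions were raised in \cite[Remark~3.5]{DMM} and
\cite[Section~3]{Mil}, and much is now known about them.  Kahle and
Miller \cite{KM} constructed mesoprimary decompositions over any field,
from which primary decompositions, redundant in general, can be
recovered.  Eser and Matusevich \cite{EM} described the associated
primes and primary decompositions of cellular binomial ideals in all
characteristics.  As for the third question, Ojeda \cite{Oje} studied
the binomial components with least index of nilpotency, and Swanson
\cite{Swa} studied the embedded primes of the Mayr--Meyer ideals.  We
know of no earlier bound that depends only on the variables in~$P$.

This article treats the three questions together.
Theorem~\ref{t:components} gives, over any field, one formula for a
component at each associated prime, along with necessary and sufficient
conditions on $P$ and~$K$.  The main result, Theorem~\ref{t:exponent},
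makes the power explicit, and Theorem~\ref{t:lower} shows that its
doubly exponential growth cannot be avoided.  To state the outcome, let
$e(q,d)$ be the least $e$ such that a $P$-primary component containing
$\mm_J^e$ exists whenever $P$ contains at most $q$ variables and the
binomial generators have degree at most $d$ in those variables.  Write
$F_1=F_2=1$, $F_3=2,\dots$ for the Fibonacci numbers.  Over every field,
\begin{equation}\label{eq:main}
  (d/4)^{3^{\lfloor q/3\rfloor-1}}\ \le\ e(q,d)\ \le\ (4d)^{F_{q+3}},
\end{equation}
the lower bound holding for $q\ge3$ and $d\ge4^{\lfloor q/3\rfloor}$.
Nothing is assumed about the number of variables outside~$P$, or about
the degrees in which they occur.

Both sides of~\eqref{eq:main} require going past the standard estimates
of effective commutative algebra.  The upper bounds that descend from
Hermann \cite{Her} have exponents growing like $2^q$, and the
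construction of Mayr and Meyer \cite{MM}, as sharpened by Yap
\cite{Yap}, has exponents growing like $2^{q/2}$.  In~\eqref{eq:main}
the bases $\sqrt2$ and $2$ are replaced by $\sqrt[3]3=1.442\ldots$ and
$(1+\sqrt5)/2=1.618\ldots$.  These do not meet: we prove
$e(q,d)=d^{2^{\Theta(q)}}$ for large~$d$, but we do not determine the
optimal base.

The improved upper bound is not special to binomials.
Corollary~\ref{c:reg} says that a homogeneous ideal generated in degree
at most $d$ in $n\ge2$ variables has Castelnuovo--Mumford regularity at
most $(4d)^{F_{n-1}}$.  The best general bounds known to us are
$d^{2^{n-2}}$, for $n\ge3$, due to Caviglia and De~Stefani \cite{CD}, and
$(3d^3)^{2^{n-4}}$, for $n\ge4$, due to Chardin, Fall, and Nagel
\cite{CFN}.  Both refine the bound $(2d)^{2^{n-2}}$ of Galligo, Giusti,
and Caviglia--Sbarra~\cite{CS}.

\subsection*{Overview of results}

Invert the variables outside of~$P$.  The binomial generators then
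define a graph on the exponent vectors of the remaining $q$ variables.
Walking around a cycle multiplies a monomial by a unit, so each connected
component of the graph carries a lattice.  Only finite components survive
localization at~$P$, and only those whose lattices have the largest
possible rank contribute to the socle.  The socle is the kernel of a
matrix recording how these components merge under translation by unit
vectors.  Thus $P$ is associated exactly when the columns of the matrix
are dependent, and $K$ is allowed exactly when the columns that it
removes are independent.  This is the content of
Section~\ref{s:components}.

To bound the exponent, we must find a component near the origin in every
dependent set of columns.  Section~\ref{s:exponent} does so by replacing
the units on the edges with complex numbers and applying a bound valid
for arbitrary ideals.  Only the graph is carried back from~$\CC$, which
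is why the answer is the same for all fields.

The bound for arbitrary ideals comes first, in Section~\ref{s:degree}.
Hermann's method removes one variable at a time by Cramer's rule,
squaring the size of a linear system at each step.  However, after their
common factor is removed, the maximal minors of a matrix vanish only in
codimension two.  Cramer's rule therefore controls the next \emph{two}
variables at once.  The resulting delay of one step turns repeated
squaring into the Fibonacci recursion.  In the other direction,
Section~\ref{s:lower} constructs ideals in which three additional
variables cube the size of a counter.

\section{Degree bounds in polynomial rings}\label{s:degree}

The ideals in this section need not be binomial, and $\kk$ is any field.
Fix an integer $d\ge1$ and set
\begin{equation}\label{eq:D}
  D_j=(4d)^{F_j},\qquad \Pi_j=D_1\cdots D_j,\qquad \Pi_0=1.
\end{equation}
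Since $1+F_1+\dots+F_j=F_{j+2}$, we have $D_{j+2}=4d\,\Pi_j$ for
$j\ge0$.

\begin{lemma}\label{l:line}
Assume $\kk$ is infinite.  Let $B$ be a homogeneous map of rank~$r$
between finitely generated graded free modules over
$\kk[z_1,\dots,z_m]$, where $m\ge2$.  Suppose that its entries have
degree at most~$d$ and its source is generated in degrees at
most~$\delta$.  Let $\bar B$ be its restriction to a general line
in~$\PP^{m-1}$.  Then every homogeneous element of $\ker\bar B$ of degree
at least $\delta+3rd$ is the restriction of a homogeneous element
of~$\ker B$.
\end{lemma}
\begin{proof}
Assume $r>0$, and choose $r$ independent rows of~$B$; they have the same
kernel as~$B$.  For each set $\sigma$ of $r$ columns, let $p_\sigma$ be
the corresponding minor of these rows divided by the greatest common
divisor of all such minors.  The $p_\sigma$ have degree at most $rd$, and
their common zeros have codimension at least~$2$.  So on a general line,
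with coordinate ring $\kk[z_1,z_2]$, the chosen rows still have rank~$r$
and the $\bar p_\sigma$ have no common zero.  The ideal
$\fa=\<\bar p_\sigma\>$ then contains two coprime forms of degree~$rd$,
and hence all forms of degree at least~$2rd$.

For each set $\tau$ of $r+1$ columns, Cramer's rule gives a homogeneous
vector $c_\tau=\sum_{a\in\tau}\pm p_{\tau\smallsetminus a}e_a\in\ker B$
of degree at most $\delta+rd$.  Let $N\subseteq\ker\bar B$ be generated
by the~$\bar c_\tau$.  If $v\in\ker\bar B$ and $\bar p_\sigma\ne0$, then
\[
  \bar p_\sigma v=\sum_{a\notin\sigma}\pm v_a\,\bar c_{\sigma\cup a},
\]
because the difference is a kernel element supported on the independent
columns~$\sigma$.  Thus $\fa\ker\bar B\subseteq N$.

The module $\ker\bar B$ is free, being a second syzygy in two variables.
Its submodule $N$ has full rank, so $N$ has nonzero projection to each
summand.  Consequently $\ker\bar B$ has a basis in degrees at most
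$\delta+rd$.  In degrees at least $\delta+3rd$ it therefore coincides
with $\fa\ker\bar B$, and hence with~$N$.
\end{proof}

\begin{convention}\label{conv:forms}
Let $S=\kk[x_1,\dots,x_n]$, and let $I\ne0$ be generated by forms
$f_1,\dots,f_s$ of degree~$d$.  They define a map $A:G=S(-d)^s\to S$.
The symbol $|_l$ means that $x_{l+1},\dots,x_n$ are set to zero, and
$A_l=A|_l$.  For $g\in S$, let $\deg_i g$ be its degree in
$x_1,\dots,x_i$.  For $v\in G$, let $\deg_i v=d+\max_a\deg_i v_a$, so
that $\deg_i Av\le\deg_i v$.  The conditions
\[
  \deg_i<D_i\quad\text{for all } 1\le i\le j
\]
define free $\kk[x_{j+1},\dots,x_n]$-submodules $G^{(j)}\subseteq G$ and
$S^{(j)}\subseteq S$ with monomial bases.  Write
$B_j:G^{(j)}\to S^{(j)}$ for the map induced by~$A$.  Its entries have
degree at most~$d$, its rank is at most $\rank S^{(j)}\le\Pi_j$, and its
source is generated in degrees at most $d\,\Pi_j$.
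\end{convention}

\begin{defn}
The map $A$ \emph{lifts at level~$j$} if every homogeneous element of
$\ker A_j$ of degree at least $D_j$ is the restriction of a homogeneous
element of~$\ker A$.
\end{defn}

\begin{lemma}\label{l:reduce}
Suppose that $A$ lifts at levels $1,\dots,j$.  Let $j\le l\le n$, and let
$v\in G|_l$ be homogeneous.
\begin{enumerate}
\item Let $i\le j$ and $t=\deg_i v$.  If $t\ge D_i$ and
$\deg_iA_lv<t$, then subtracting a homogeneous element of $(\ker A)|_l$
from $v$ lowers $\deg_i$ without raising $\deg_{i'}$ for any $i'>i$.
\item If $A_lv\in S^{(j)}$, then $v\in G^{(j)}|_l+(\ker A)|_l$.
\item The $\kk[x_{j+1},\dots,x_n]$-torsion submodule of $S/I$ embeds in
$\coker B_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the part of $v$ with $\deg_i$ equal to $t$ as $\sum_\mu\mu v_\mu$,
where the $\mu$ are distinct monomials in $x_{i+1},\dots,x_l$ and each
$v_\mu\in G|_i$ is nonzero and homogeneous of degree~$t$.  The
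corresponding part of $A_lv$ is $\sum_\mu\mu A_iv_\mu$, and it vanishes.
Hence each $v_\mu$ lifts to some $\tau_\mu\in\ker A$ of degree~$t$.
Subtracting $\sum_\mu\mu\tau_\mu|_l$ lowers~$\deg_i$.  For $i'>i$ we have
$\deg_{i'}(\mu\tau_\mu)\le\deg_{i'}\mu+t\le\deg_{i'}v$.  This proves
item~1.  For item~2, apply item~1 repeatedly with $i=j$, then with
$i=j-1$, and so on.

By item~2 with $l=n$, the map $\coker B_j\to S/I$ is injective.  We show
that its image contains the torsion.  Let $g$ be a form with $hg\in I$
for a nonzero form $h\in\kk[x_{j+1},\dots,x_n]$.  If $g\notin S^{(j)}$,
take the largest $i\le j$ with $t=\deg_ig\ge D_i$, and let $g'$ be the
part of $g$ with $\deg_i$ equal to~$t$.  By item~1 we can write $hg=Av$
with $\deg_iv\le t$, so $hg'\in(I|_i)S$.  As $S/(I|_i)S$ is free over
$\kk[x_{i+1},\dots,x_n]$, it follows that $g'\in(I|_i)S$.  Write
$g'=\sum_\mu\mu A_iw_\mu$, with distinct monomials $\mu$ in
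$x_{i+1},\dots,x_n$, with $w_\mu\in G|_i$ of degree~$t$, and with no zero
summand.  As before, subtracting $\sum_\mu\mu Aw_\mu\in I$ from $g$
lowers $\deg_i$ and raises no later $\deg_{i'}$.  Repeating this moves
$g$ into~$S^{(j)}$.
\end{proof}

\begin{theorem}\label{t:lift}
After a field extension and a generic linear change of coordinates, $A$
lifts at every level $1,\dots,n$.
\end{theorem}
\begin{proof}
Adjoin indeterminates $\gamma_{il}$ for $i>l$.  For $l=1,\dots,n-1$, in
this order, apply the substitution $\theta_l$ that sends $x_i$ to
$x_i+\gamma_{il}x_l$ for all $i>l$.

At level~$1$ we have $f_a|_1=c_ax_1^d$, with some $c_b\ne0$.  The vectors
$c_be_a-c_ae_b$ generate $\ker A_1$.  Their multiples by $x_1^d$ have
degree $2d\le D_1$ and lift to the syzygies $f_be_a-f_ae_b$.

Now let $0\le j\le n-2$ and assume lifting at levels $1,\dots,j$.  For
$l>j$, the substitution $\theta_l$ fixes $x_1,\dots,x_j$ and preserves
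$\kk[x_{j+1},\dots,x_n]$, so it acts on $B_j$ entry by entry.  Thus $B_j$
is obtained from a matrix $B'$ over the field
$\kk(\gamma_{il}\mid l\le j)$ by a lower unitriangular change of the
variables $x_{j+1},\dots,x_n$, whose entries are new indeterminates.
Setting $x_{j+3}=\dots=x_n=0$ in $B_j$ restricts $B'$ to the line spanned
by the first two columns of that change, which is a generic line.  So
Lemma~\ref{l:line} applies to $\bar B_j=B_j|_{j+2}$.

Let $v\in\ker A_{j+2}$ be homogeneous of degree at least $D_{j+2}$.  By
Lemma~\ref{l:reduce}(2), we may assume $v\in G^{(j)}|_{j+2}$, and then
$v\in\ker\bar B_j$.  Since $\delta+3rd\le4d\,\Pi_j=D_{j+2}$, the vector
$v$ lifts to $\ker B_j\subseteq\ker A$.
\end{proof}

\begin{cor}\label{c:reg}
A nonzero homogeneous ideal $I$ generated in degrees at most $d$ in
$n\ge2$ variables satisfies $\reg I\le(4d)^{F_{n-1}}$.
\end{cor}
\begin{proof}
Regularity is unchanged by field extension.  Apply Theorem~\ref{t:lift}
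to a basis of~$I_d$, and put $m=D_{n-1}$.  Let $2\le l\le n$, and suppose
$x_lg=A_lv$ with $g$ of degree~$m$.  Then $v|_{l-1}\in\ker A_{l-1}$ lifts
to some $\tau\in\ker A$.  So $v-\tau|_l=x_lw$ for some~$w$, and
$g=A_lw$.  Thus $(I|_l:x_l)_m=(I|_l)_m$ for $l=n,\dots,2$, and
$(I|_1)_m=\kk[x_1]_m$.  For an ideal generated in degrees at most~$m$,
these conditions imply $m$-regularity \cite[Theorem~1.10]{BS}.
\end{proof}

\begin{remark}
For $n=4$ the bound is $16d^2$.  This is optimal up to the constant,
since Caviglia's ideal $\<x^d,y^d,xz^{d-1}-yw^{d-1}\>$ has regularity
$d^2-1$ \cite{Cav}.
\end{remark}

We now pass to inhomogeneous ideals in $\kk[\xx]=\kk[x_1,\dots,x_q]$.

\begin{lemma}\label{l:length}
Let $q\ge1$, and let $I\subseteq\kk[\xx]$ be generated in degrees at
most~$d$.  Every finite-dimensional ideal $H$ of $\kk[\xx]/I$ has
dimension at most $D_{q+1}/4$.
\end{lemma}
\begin{proof}
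Assume $I\ne0$.  Homogenize the generators to forms of degree exactly~$d$
in $n=q+1$ variables, and let $M$ be the quotient by these forms.  Let
$H'\subseteq M$ be the largest submodule of Krull dimension at most~$1$.
On the original affine chart $H'$ contains~$H$, so $\dim H'_t\ge\dim H$
for $t\gg0$.

Extend the field and change coordinates as in Theorem~\ref{t:lift}.  By
its dimension, $H'$ is torsion over $\kk[x_{n-1},x_n]$.  It therefore
embeds in the torsion of $\coker B_{n-2}$, by Lemma~\ref{l:reduce}(3).
Let $r=\rank B_{n-2}$.  The Smith normal forms at the points of $\PP^1$
show that, in large degrees, the dimension of this torsion is the degree
of the greatest common divisor of the $r\times r$ minors.  That degree is
at most $rd\le d\,\Pi_{n-2}=D_n/4$.
\end{proof}

\begin{theorem}\label{t:general}
Let $I\subseteq\kk[x_1,\dots,x_q]$ be generated in degrees at most~$d$,
let $\rr\supseteq I$ be prime, and set $R=(\kk[\xx]/I)_\rr$.  No nonzero
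element of $R$ that is killed by a power of\/ $\rr$ lies in $\rr^\eps R$,
where
\[
  \eps=\eps(q,d)=2^{-q}(4d)^{F_{q+3}}.
\]
\end{theorem}
\begin{proof}
Choose variables that form a transcendence basis of the residue field
of~$\rr$, move them into the ground field, and pass to its algebraic
closure.  Localizing at a point over $\rr$ gives a faithfully flat local
extension of $R$ with zero-dimensional closed fiber.  Since $\eps$
increases with~$q$, we may therefore assume that $\kk$ is algebraically
closed and, after translation, that $\rr=\<\xx\>$.

Choose independent linear forms $\ell_1,\dots,\ell_q$ so that
$\ell_{j+1}$ avoids the nonmaximal associated primes of $R/\fa_j$, where
$\fa_j=\<\ell_1,\dots,\ell_j\>R$.  For $0\le j<q$, the
$\ell_{j+1}$-power torsion of $R/\fa_j$ is its $\rr$-power torsion.  By
Lemma~\ref{l:length}, it has length at most $\nu_j=D_{q-j+1}/4$, so it is
killed by $\ell_{j+1}^{\nu_j}$.

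At every nonmaximal prime of~$R$, the forms $\ell_1,\dots,\ell_j$ are a
regular sequence or generate the unit ideal.  Hence
$\fa_j^c/\fa_j^{c+1}$ is the quotient of a free $R/\fa_j$-module by a
submodule of finite length.  Its $\ell_{j+1}$-power torsion thus lifts to
the free module, and is also killed by $\ell_{j+1}^{\nu_j}$.  Filtering
by powers of $\fa_j$, we find that $\ell_{j+1}^{b\nu_j}$ kills the
$\ell_{j+1}$-power torsion of $R/\fa_j^b$.

Let $f\ne0$ be killed by a power of~$\rr$, and suppose $f\notin\fa_j^b$.
If $f\equiv\ell_{j+1}^{b\nu_j}g$ modulo~$\fa_j^b$, then $g$ is
$\ell_{j+1}$-power torsion in $R/\fa_j^b$, forcing $f\in\fa_j^b$.  So $f$
lies outside $\fa_j^b+\<\ell_{j+1}^{b\nu_j}\>$, which contains
$\fa_{j+1}^{b(1+\nu_j)}$.  Starting from $\fa_0=0$ and $b=1$, we conclude
that $f\notin\rr^bR$ for
\[
  b=\prod_{j=0}^{q-1}(1+\nu_j)\le2^{-q}D_2\cdots D_{q+1}\le\eps.\qedhere
\]
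\end{proof}

\section{Primary components over any field}\label{s:components}

Fix a field $\kk$ of characteristic $p\ge0$, an ideal
$I\subseteq\kk[\ttt]=\kk[t_1,\dots,t_n]$ with a finite set of binomial
generators, and a prime $P\supseteq I$.  Put $R_P=(\kk[\ttt]/I)_P$.  Its
\emph{socle} is the annihilator of $P$ in~$R_P$, and it is nonzero
exactly when $P$ is associated to~$I$.

Call a $P$-primary ideal $\cC\supseteq I$ \emph{valid} if $\cC R_P$ meets
the socle trivially.  The valid ideals at associated primes are exactly
the components of minimal primary decompositions.  Indeed, in such a
decomposition, the components at primes other than $P$ contain the socle
after localization, so the component at $P$ is valid.  Conversely, choose
a valid ideal for each associated prime, and let $N$ be their
intersection.  An associated prime $P$ of $N/I$ would be associated
to~$I$ and would give a nonzero socle element in $NR_P$.  Hence $N=I$.

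\begin{convention}\label{conv:P}
Let $J=\{j\mid t_j\notin P\}$.  Rename the variables in $P$ as
$x_1,\dots,x_q$, and let $\mm_J$ be the ideal they generate.  Let
$\Lambda=\kk[\ZZ^J]$ be the Laurent polynomial ring in the other
variables, with unit group
$\Gamma=\{\lambda\ttt^\alpha\mid\lambda\in\kk^*,\ \alpha\in\ZZ^J\}$.  We
use the same letters for ideals of $\kk[\ttt]$ and their extensions to
$\Lambda[\xx]$.  There, $P=\pp+\mm_J$ for a prime $\pp\subset\Lambda$.
Up to a unit, each generator of $I$ is a monomial $\xx^a$ or a binomial
$\xx^a-\gamma\xx^b$ with $\gamma\in\Gamma$; here $a=b$ is allowed.
\end{convention}

The following graph encodes the congruence of \cite{DMM} modulo
translation by~$\ZZ^J$.  Its lattices correspond to the associated
lattices and stabilizers of \cite{ES,KM,EM}.

\begin{defn}
The graph $\cG$ has vertex set $\NN^q$.  For each generator
$\xx^a-\gamma\xx^b$ and each $w\in\NN^q$, it has an edge from $a+w$ to
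$b+w$ with \emph{gain}~$\gamma$; in the reverse direction the gain
is~$\gamma^{-1}$.  The gain of a walk is the product of the gains of its
steps.  A \emph{class} is a connected component of~$\cG$.  It is
\emph{null} if it contains the exponent of a multiple of a monomial
generator.

For a class~$C$, let $H_C\subseteq\Gamma$ be the group of gains of closed
walks in~$C$.  Set $\jj_C=\Lambda$ if $C$ is null, and
$\jj_C=\<\gamma-1\mid\gamma\in H_C\>$ otherwise.  Choose a point
$u_C\in C$ and, for each $u\in C$, the gain $g(u)$ of a walk from $u$
to~$u_C$.  The class $C$ is \emph{$P$-bounded} if it is finite and
$\jj_C\subseteq\pp$.
\end{defn}

Each translate $C+e_i$ lies in a single class~$C'$, and
$H_C\subseteq H_{C'}$.

\begin{lemma}\label{l:sum}
As $\Lambda$-modules,
$\Lambda[\xx]/I=\bigoplus_C(\Lambda/\jj_C)\,\xx^{u_C}$, and
$\xx^u=g(u)\xx^{u_C}$ for $u\in C$.  Moreover,
\[
  R'=\bigoplus_{C\ P\text{\rm-bounded}}\Lambda_C\,\xx^{u_C},
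  \qquad\text{where }\Lambda_C=(\Lambda/\jj_C)_\pp,
\]
is a quotient ring of $\Lambda_\pp[\xx]/I$ that injects into its
localization $R'_P=R_P$.
\end{lemma}
\begin{proof}
As a $\Lambda$-module, $I$ is spanned by the edge relations and the
multiples of the monomial generators.  Each of these involves a single
class.  The edges of a spanning tree of $C$ express all of its monomials
in terms of~$\xx^{u_C}$, and the remaining relations generate~$\jj_C$.

The summands for infinite classes form an ideal, and the summands with
$\jj_C\not\subseteq\pp$ vanish on localizing at~$\pp$.  So $R'$ is a
quotient ring.  By Dickson's lemma, an infinite class contains points $u$
and $u+w$ with $0\ne w\in\NN^q$.  Then $\xx^u(1-\gamma\xx^w)\in I$ for
some~$\gamma$, so the class vanishes in~$R_P$, as in
\cite[Section~2]{DMM}.  Hence $R'_P=R_P$.  Finally, $R'/\mm_J^eR'$ is
local with maximal ideal~$P$, and it is the sum of the summands whose
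classes lie entirely in degrees less than~$e$.  Every nonzero element of
$R'$ survives in it for large~$e$, and hence survives in~$R_P$.
\end{proof}

Let $L$ be the lattice of all $\alpha\in\ZZ^J$ such that $\ttt^\alpha$ is
congruent modulo $\pp$ to a scalar $\rho(\alpha)\in\kk^*$.  For a
sublattice $L'\subseteq L$, put
\[
  \jj(L')=\<\ttt^\alpha-\rho(\alpha)\mid\alpha\in L'\>\subseteq\pp.
\]
This ideal is generated by a regular sequence of length $\rank L'$
\cite[Theorem~2.1]{ES}.  If $C$ is $P$-bounded, then every element of
$H_C$ is congruent to~$1$ modulo~$\pp$.  So
$H_C=\{\rho(\alpha)^{-1}\ttt^\alpha\mid\alpha\in L_C\}$ for a sublattice
$L_C\subseteq L$, and $\jj_C=\jj(L_C)$.

\begin{defn}\label{d:matrix}
A $P$-bounded class $C$ is \emph{full} if $\rank L_C=\height\pp$.  The
\emph{merging matrix} $\partial_P$, over the residue field of~$\pp$, has
a column for each full class~$C$ and a row for each pair $(i,C')$ with
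$1\le i\le q$ and $C'$ full.  The entry is the residue of $g(u_C+e_i)$ if
$C+e_i\subseteq C'$ and the index $[L_{C'}:L_C]$ is invertible in~$\kk$.
Otherwise the entry is zero.  Kernel vectors are required to have finite
support.
\end{defn}

\begin{prop}\label{p:socle}
The socle of $R_P$ is isomorphic to $\ker\partial_P$.  The isomorphism
preserves the set of classes on which an element is supported.
\end{prop}
\begin{proof}
Since $P$ is maximal in~$R'$, the socle of $R_P$ is the annihilator of
$P$ in~$R'$.  Each $\Lambda_C$ is a local complete intersection of
dimension $\height\pp-\rank L_C$.  The annihilator of $\pp$ in it is
therefore zero unless $C$ is full, and one-dimensional when $C$ is full.
In the latter case, choose a generator $s_C$ that depends only on the
ideal~$\jj_C\Lambda_\pp$.

Let $C$ be full, with $C+e_i\subseteq C'$.  If $C'$ is not $P$-bounded,
then $x_i$ kills the summand for~$C$.  Otherwise $C'$ is full, and $x_i$
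acts as $g(u_C+e_i)$ times the natural surjection
$\Lambda_C\to\Lambda_{C'}$.  This surjection kills $s_C$ unless it is an
isomorphism, in which case it sends $s_C$ to~$s_{C'}$.

It remains to decide when it is an isomorphism.  Let $W=L_{C'}/L_C$.
Rescaling by $\rho$ identifies $\kk[L_{C'}]/\jj(L_C)$ with the group
algebra~$\kk[W]$.  The ring $\Lambda/\jj_C$ is free over $\kk[W]$, and
the augmentation ideal $\nn$ generates the image of~$\jj_{C'}$.  By
faithful flatness, the surjection is an isomorphism exactly when
$\nn_\nn=0$.  This says that $\nn/\nn^2=\kk\otimes W$ vanishes, or in
other words that $|W|$ is invertible in~$\kk$.
\end{proof}

Suppose that a full class exists, so $\rank L=\height\pp$.  Let
$K\subsetneq\kk[\xx]$ be a monomial ideal containing a power of
each~$x_i$.  Let $\cB_K$ be the finite set of $P$-bounded classes that
contain no exponent of a monomial in~$K$.  It includes the class~$\{0\}$,
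because $I\subseteq P$.  Let $L_K\subseteq L$ be the intersection of the
lattices $L_C$ of the full classes in~$\cB_K$, with $L_K=L$ if there are
none.  For $C\in\cB_K$, let $\qq_C\subset\Lambda$ be the $\pp$-primary
component of $\jj(L_C+L_K)$.  Define
\begin{equation}\label{eq:component}
  \cC_K=\kk[\ttt]\cap\Big(I+\sum_{C\in\cB_K}\qq_C\,\xx^{u_C}
  +\sum_{u\notin\bigcup\cB_K}\Lambda\,\xx^u\Big),
\end{equation}
the sum being taken in~$\Lambda[\xx]$.

\begin{theorem}\label{t:components}
Let $I$ be a binomial ideal over any field, and let $P\supseteq I$ be
prime.
\begin{enumerate}
\item The prime $P$ is associated to $I$ if and only if the columns of
$\partial_P$ are linearly dependent.
\end{enumerate}
Assume that $P$ is associated, and fix $K$ as above.
\begin{enumerate}\setcounter{enumi}{1}
\item The ideal $\cC_K$ is $P$-primary and contains $I+K$.  Its monomials
are those whose exponent in $\xx$ lies in no class of~$\cB_K$.  It is
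binomial if\/ $\kk$ is algebraically closed.
\item The ideal $\cC_K$ is a valid $P$-primary component of $I$ if and
only if the columns of $\partial_P$ indexed by the full classes outside
of $\cB_K$ are linearly independent.  If they are dependent, then no
valid $P$-primary component contains~$K$.
\end{enumerate}
\end{theorem}
\begin{proof}
Item~1 follows from Proposition~\ref{p:socle}.  By Lemma~\ref{l:sum},
\[
  R_P/(K+\jj(L_K))R_P=\bigoplus_{C\in\cB_K}
  \big(\Lambda/\jj(L_C+L_K)\big)_\pp\,\xx^{u_C}.
\]
Each summand is nonzero, and has finite length because
$\rank L_K=\height\pp$.  The kernel of the map from $\kk[\ttt]$ to this
Artinian local ring is~$\cC_K$.  So $\cC_K$ is $P$-primary and has the
stated monomials.

If $\kk$ is algebraically closed, then $\qq_C=\jj(L')$, where $L'$
consists of the elements of $L$ whose order modulo $L_C+L_K$ is
invertible in~$\kk$ \cite[Corollaries~2.2 and~2.5]{ES}.  Then $\cC_K$ is
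the saturation of a binomial ideal by a monomial, so it is binomial
\cite[Corollary~1.7]{ES}.

For a full class $C\in\cB_K$ we have $L_K\subseteq L_C$, so its summand
is unchanged in the displayed quotient.  A socle element therefore lies
in $\cC_KR_P$ exactly when its support avoids~$\cB_K$, and in that case
it lies in~$KR_P$.  Proposition~\ref{p:socle} now gives item~3.
\end{proof}

\begin{remark}
If $P$ is minimal over~$I$, then $R_P$ has finite length.  There are then
finitely many $P$-bounded classes, all of them full, and any $K$ avoiding
them gives the unique component.  Over $\CC$ every $\qq_C$ equals~$\pp$,
and \eqref{eq:component} is the component of \cite[Theorem~3.2]{DMM}.
\end{remark}

\section{Exponents of embedded components}\label{s:exponent}

Keep the notation of Section~\ref{s:components}.  Assume that every term
of every generator of $I$ has degree at most $d$ in $x_1,\dots,x_q$,
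where $d\ge1$.  Let $\eps=\eps(q,d)$ be as in Theorem~\ref{t:general}.
That theorem cannot be applied directly to~$I$, since we have no control
over the variables outside of~$P$.  We use it instead to constrain the
graph~$\cG$.

\begin{defn}
For $\sigma\subseteq\{1,\dots,q\}$, let $\cG_\sigma$ be the graph on
$\NN^\sigma$ obtained by projecting the vertices and edges of~$\cG$.  The
image of a class $C$ lies in a single component of~$\cG_\sigma$.  We say
that $\sigma$ \emph{confines}~$C$ if all coordinates of all points of
that component are less than~$\eps$.  The empty set confines~$C$, and so
does any union of sets that confine~$C$.  Write $\sigma(C)$ for the
largest set that confines~$C$.
\end{defn}

\begin{lemma}\label{l:separate}
Let $C$ be a $P$-bounded class, and let $C'$ be the class containing
$C+e_i$.
\begin{enumerate}
\item If $C''\ne C$ is $P$-bounded and $C''+e_i\subseteq C'$, then
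$i\in\sigma(C)\cup\sigma(C'')$.
\item If $C'$ is infinite, or is null, or has $H_{C'}\ne H_C$, then
$i\in\sigma(C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a homomorphism $\chi:\Gamma\to\CC^*$ as follows.  In item~2, if
$H_{C'}\ne H_C$, take $\chi$ trivial on $H_C$ but not on~$H_{C'}$; this
is possible because characters separate the points of the abelian
group~$\Gamma/H_C$.  In all other cases take $\chi$ trivial.

Let $I'\subseteq\CC[\xx]$ be generated by the monomial generators $\xx^a$
of $I$ and the binomials $\xx^a-\chi(\gamma)\xx^b$.  This ideal is
generated in degrees at most~$d$, and its graph is~$\cG$, with $\chi$
applied to the gains.  It is contained in~$\<\xx\>$, since $\{0\}$ is a
non-null class and $\chi$ is trivial on $H_{\{0\}}\subseteq H_C$.  Let
$f=\xx^{u_C}-\xx^{u_{C''}}$ in item~1, and $f=\xx^{u_C}$ in item~2.  By
Lemma~\ref{l:sum} for $I'$ and the prime $\<\xx\>$, we have $f\ne0$ and
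$x_if=0$ in $(\CC[\xx]/I')_{\<\xx\>}$.

Let $\rr\subseteq\<\xx\>$ be a prime minimal over the annihilator of $f$
in this ring, and put $\sigma=\{l\mid x_l\in\rr\}$.  Then $i\in\sigma$.
In $R=(\CC[\xx]/I')_\rr$, the element $f$ is nonzero and is killed by a
power of~$\rr$.  By Theorem~\ref{t:general}, some monomial $\xx^v$ of $f$
lies outside~$\rr^\eps R$.

Consider a walk in $\cG_\sigma$ from the image of $v$ to a point~$y$.  It
lifts to a walk in $\cG$ starting at $v+w$, for any sufficiently large
$w$ supported off~$\sigma$.  The variables not indexed by $\sigma$ are
units in~$R$, so $\xx^v$ is a unit multiple of~$\xx^y$.  Hence $y$ has
degree less than~$\eps$.  Thus $\sigma$ confines the class of~$v$.
\end{proof}

\begin{theorem}\label{t:exponent}
Let $I$ be a binomial ideal over any field, and let $P$ be an associated
prime containing exactly $q$ of the variables.  Suppose that the binomial
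generators of $I$ have degree at most $d$ in these variables, where
$d\ge1$.  Then $\cC_K$ is a valid $P$-primary component of $I$ whenever
\[
  K\subseteq\mm_J^e,\qquad\text{where } e=(4d)^{F_{q+3}}.
\]
\end{theorem}
\begin{proof}
Since $e=2^q\eps\ge q\eps$, every monomial in $K$ has an exponent that is
at least~$\eps$.  So a full class confined by $\{1,\dots,q\}$ belongs
to~$\cB_K$.  By Theorem~\ref{t:components}(3), it suffices to find such a
class in the support $\cS$ of any nonzero vector in $\ker\partial_P$.

Choose $C\in\cS$ with $\sigma(C)$ of maximal size.  Suppose that some $i$
is not in $\sigma(C)$, and let $C'$ be the class containing $C+e_i$.  By
Lemma~\ref{l:separate}(2), $C'$ is finite, is not null, and has
$H_{C'}=H_C$.  So $C'$ is full, and column $C$ has a nonzero entry in row
$(i,C')$.  Another column $C''\in\cS$ must have a nonzero entry in the
same row, and then $C''+e_i\subseteq C'$.

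Because $i\notin\sigma(C)$, the classes $C$, $C'$, and $C''$ all map to
the same component of $\cG_{\sigma(C)}$.  Hence
$\sigma(C)\subseteq\sigma(C'')$, and equality holds by maximality.  But
then $i\notin\sigma(C)\cup\sigma(C'')$, contrary to
Lemma~\ref{l:separate}(1).  Therefore $\sigma(C)=\{1,\dots,q\}$.
\end{proof}

Taking $K=\mm_J^e$ at each associated prime gives a minimal primary
decomposition of $I$ in which every component is specified
by~\eqref{eq:component}.  It also gives the upper bound
in~\eqref{eq:main}.

\section{Examples, lower bounds, and further directions}\label{s:lower}

We begin with two small examples of Theorem~\ref{t:components}, and then
construct ideals for which the exponent must be large.

\begin{example}
Let $I=\<x^2-xy,xy-y^2\>$ and $P=\<x,y\>$, as in \cite[Section~2]{DMM}.
The classes are those of $1$, $x$, and~$y$, together with one class in
each degree at least~$2$.  All are full.  The columns of $x$ and $y$ are
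equal, and their difference spans $\ker\partial_P$.  So $\cC_K$ is valid
exactly when $K$ does not contain both $x$ and~$y$.  This accounts for
the components $\<x^2,y\>$ and $\<x,y^2\>$ found there.
\end{example}

\begin{example}
The ideal $I=\<x(t^2-1),x^2(t-1),x^3\>$ comes from the introduction of
\cite{KM}.  For $P=\<t-1,x\>$, the $P$-bounded classes are $\{0\}$,
$\{1\}$, and $\{2\}$, with lattices $0$, $2\ZZ$, and~$\ZZ$.  The last two
are full.  The matrix $\partial_P$ has rank~$1$ if $p\ne2$, and vanishes
if $p=2$.  Take $K=\<x^3\>$, so that $L_K=2\ZZ$.  Then
$\cC_K=\<t-1,x^3\>$ if $p\ne2$, and $\cC_K=\<t^2-1,x^2(t-1),x^3\>$ if
$p=2$.
\end{example}

The construction below follows the recursive plan of Lipton \cite{Lip}
and Mayr--Meyer \cite{MM}.  Yap's version \cite{Yap} spends two counters
on each squaring, whereas ours spends three on each cubing.  Its carrying
rule resembles the equations of the monomial curves in~\cite{CF}.

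A \emph{machine} has finitely many states, and counters with values
in~$\NN$.  A \emph{rule} $h\xrightarrow{w}h'$ permits a step, in either
direction, between the configurations $(h,u)$ and $(h',u+w)$, provided
that $u$ and $u+w$ are nonnegative.  Fix $c\ge1$ and put $Q_m=c^{3^m}$.
Given an integer vector $v$ indexed by some \emph{outer} counters, we
define a machine $\cM_m(v)$ with $3m$ further \emph{inner} counters and
two \emph{end states} $s$ and~$f$.

The machine $\cM_0(v)$ has the single rule $s\xrightarrow{cv}f$.  For
$m\ge1$, write $h\overset{w}{\Longrightarrow}h'$ for a copy of
$\cM_{m-1}(w)$ whose end states are identified with $h$ and~$h'$, and
whose other states are new.  All copies share the same $3m-3$ inner
counters.  The machine $\cM_m(v)$ has three more inner counters
$(y_1,y_2,y_3)$, which are outer for the copies.  It is assembled on the
five states $s,h,h',h'',f$ as follows, where triples refer to
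$(y_1,y_2,y_3)$:
\begin{gather*}
  s\overset{(1,0,1)}{\Longrightarrow}h
  \overset{(-2,0,0)}{\Longrightarrow}f,\\
  h\xrightarrow{(-1,1,0)}h'\overset{v}{\Longrightarrow}h,
  \qquad\qquad
  h\xrightarrow{(1,0,-1)}h''\overset{(1,-1,0)}{\Longrightarrow}h.
\end{gather*}
By induction, $\cM_m(v)$ has $4^m+1$ states.  If the positive and
negative parts $v_+$ and $v_-$ have degree at most~$2$, then the positive
and negative parts of every rule have degree at most~$2c$.

\begin{lemma}\label{l:machine}
The machine $\cM_m(v)$ has the following properties.
\begin{enumerate}
\item Suppose a walk starts at an end state with all inner counters zero,
and stops at an end state.  Then the inner counters are again zero.  The
outer counters change by $Q_mv$ if the walk goes from $s$ to~$f$, by
$-Q_mv$ if it goes from $f$ to~$s$, and by~$0$ otherwise.
\item If the outer vectors $u$ and $u+Q_mv$ are nonnegative, then some
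walk joins $(s,0,u)$ to $(f,0,u+Q_mv)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both claims are clear for $m=0$.  Let $m\ge1$ and $Q=Q_{m-1}$.

For item~1, cut the walk at its visits to the five displayed states.  By
induction, the lower $3m-3$ counters vanish at every such visit.
Moreover, each piece inside a copy of $\cM_{m-1}(w)$ either has no effect
or crosses the copy with effect~$\pm Qw$.  Hence $y_1+y_2+y_3$ equals
$2Q$ at $h,h',h''$ and equals $0$ at $s$ and~$f$.  This proves that the
inner counters end at zero.

Let $n_0\in\{0,\pm1\}$ be the net number of passages from $s$ to~$f$.
Let $n_1$ and $n_2$ be the net numbers of circuits of the loops through
$h'$ and~$h''$.  The total change in $(y_1,y_2,y_3)$ is
\[
  n_0(-Q,0,Q)+n_1(-1,1,0)+n_2(Q+1,-Q,-1)=0.
\]
So $n_2=Qn_0$ and $n_1=Q^2n_0$.  The outer counters change by
$n_1Qv=n_0Q_mv$.

For item~2, cross from $s$ to $h$, arriving at $(Q,0,Q)$.  From
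$(Q+k,0,Q-k)$ with $0\le k<Q$, run the first loop $Q$ times and the
second loop once.  This leads to $(Q+k+1,0,Q-k-1)$.  After $Q$ rounds we
reach $(2Q,0,0)$ and cross to~$f$.  Between crossings, the outer counters
lie on the segment from $u$ to $u+Q_mv$.  All the crossings are therefore
possible by induction.
\end{proof}

\begin{theorem}\label{t:lower}
Let $m\ge0$ and $d\ge4^{m+1}$.  Over any field, there is a binomial ideal
in $3m+3$ variables, generated in degrees at most~$d$, with an associated
prime $P$ such that no valid $P$-primary component contains $\mm_J^e$ for
$e<(d/4)^{3^m}$.
\end{theorem}
\begin{proof}
Take $c=\lfloor(d-4^m)/2\rfloor\ge d/4$, and consider $\cM_m(-1)$ with a
single outer counter~$z$.  Use one variable for each counter.  Identify
the states with the $4^m+1$ monomials of degree $4^m$ in two additional
variables.  Let $I$ be generated by the monomial $f$ and by the binomials
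$h\,\mathbf y^{w_-}-h'\,\mathbf y^{w_+}$ for the rules
$h\xrightarrow{w}h'$, where $\mathbf y$ lists the counter variables.
These generators have degree at most $4^m+2c\le d$.

The binomials preserve the degree in the two state variables.  In degree
$4^m$, the walks in the graph of $I$ are exactly the walks of the
machine.  So by Lemma~\ref{l:sum}, a monomial of this degree lies in $I$
exactly when its configuration can reach the state~$f$.
Lemma~\ref{l:machine} shows that $g=sz^{Q_m-1}$ satisfies $g\notin I$ and
$zg\in I$.

Let $P$ be a minimal prime of $(I:g)$.  It is associated to~$I$ and
contains~$z$, so $g\in\mm_J^{Q_m-1}$.  The ideal $gR_P$ is nonzero and
has finite length, so it meets the socle.  No valid $P$-primary component
can contain~$g$.  Since $Q_m\ge(d/4)^{3^m}$, the theorem follows.
\end{proof}

Taking $m=\lfloor q/3\rfloor-1$ gives the lower bound
in~\eqref{eq:main}.  Unlike Yap's construction, ours needs $d$ to grow
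with the number of variables, because the states are encoded by
monomials of degree~$4^m$.

The main question left open is the exact growth of the exponent.  Set
\[
  \kappa(q)=\limsup_{d\to\infty}\frac{\log e(q,d)}{\log d}.
\]
We have shown that $3^{\lfloor q/3\rfloor-1}\le\kappa(q)\le F_{q+3}$.
Does $\kappa(q)^{1/q}$ converge, and if so, is its limit $\sqrt[3]3$?
The proof of Theorem~\ref{t:lift} bounds a minor of $B_j$ by adding the
degrees of all of its rows.  This is wasteful when $B_j$ splits into
many small blocks, and exploiting such structure seems the most promising
way to lower the upper bound.

\end{document}
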